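\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\rt}{{\mathbb R}^3}
\newcommand{\ve}{\varepsilon}
\newcommand{\NN}{\mathcal N}
\newcommand{\dt}{\partial_t}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the sharp asymptotics of 3D steady Navier-Stokes flows near Landau solutions of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We expand steady exterior Navier-Stokes flows up to the order $|x|^{-2}$, both for small flows and for axi-symmetric flows of arbitrary size which are nearly scale-invariant at large distances. The difference from the Landau solution is $O(|x|^{-2})$ if the force or the outflow vanishes, and has the exact order $|x|^{-2}\log|x|$ otherwise.
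\end{abstract}

\section{Introduction}

Let $u,p$ be a smooth solution of
\begin{equation}\label{nse}
-\Delta u+u\nabla u+\nabla p=0,\qquad \div u=0
\end{equation}
in the region $\{x\in\rt:|x|>R_0\}$, and suppose that
\begin{equation}\label{bound}
|u(x)|\le M/|x|.
\end{equation}
No boundary condition is imposed. The force $b\in\rt$ and the outflow $Q$ are
\begin{equation}\label{force}
b_i=\int_{|x|=R}(p\delta_{ij}+u_iu_j-\partial_ju_i-\partial_iu_j)n_j,
\qquad Q=\int_{|x|=R}u\cdot n .
\end{equation}
Neither depends on $R$. We write $U^b,P^b$ for the Landau solution \cite{Landau} with force $b$, with $U^0=0$. By \cite{Sverak}, every smooth $(-1)$-homogeneous solution in $\rt\setminus\{0\}$ is of this form.

Korolev and \v Sver\'ak \cite{KS} proved that $u=U^b+O(|x|^{-\alpha})$ if $1<\alpha<2$ and $M$ is below a threshold depending on $\alpha$. They conjectured that $\alpha=2$ is admissible, and raised the possibility that $M$ need not be small. Jia and \v Sver\'ak \cite{JS} recently obtained $\alpha=2$ for small $M$ and $Q=0$. Here we settle the question of the rate for all small solutions, and we obtain the same expansion for a class of solutions with arbitrarily large $M$ and $b$.

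Call $u$ \emph{$N$-symmetric} if it is invariant under the rotation by $2\pi/N$ about the $x_3$-axis. An axi-symmetric field, with or without swirl, is $N$-symmetric for every $N$.

\begin{Theorem}\label{main}
There are $\ve_0>0$, a function $k\colon[0,\infty)\to(0,\infty)$ and, for every $M>0$, numbers $\ve(M)>0$ and $N_0(M)$ with the following property. Let $u,p$ satisfy \eqref{nse} and \eqref{bound} for $|x|>R_0$, and assume that either
\begin{itemize}
\item[(a)] $M\le\ve_0$, or
\item[(b)] $M$ is arbitrary, $u$ is $N$-symmetric for some $N\ge N_0(M)$, and
\begin{equation}\label{slow}
\limsup_{|x|\to\infty}\;x\cdot\nabla(x\cdot u)<\ve(M).
\end{equation}
\end{itemize}
Then, as $|x|\to\infty$,
\begin{align}
u&=U^b+k(|b|)\,Q\log|x|\;(b\cdot\nabla)U^b+V+O(|x|^{-2-\eta}),\label{expu}\\
p-p_0&=P^b+k(|b|)\,Q\log|x|\;(b\cdot\nabla)P^b+\Pi+O(|x|^{-3-\eta}).\label{expp}
\end{align}
Here $\eta=\eta(|b|)>0$, $p_0$ is a constant, and $V,\Pi$ are smooth in $\rt\setminus\{0\}$ and homogeneous of degrees $-2$ and $-3$. The expansions can be differentiated any number of times. In particular, $u-U^b=O(|x|^{-2})$ if and only if $Qb=0$.
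\end{Theorem}

\begin{Remark}
Since $x\cdot U^b$ is $0$-homogeneous, the one-sided condition \eqref{slow} is necessary for the conclusion. Every pair $b\ne0$, $Q\in\mathbb R$ occurs (Lemma~\ref{exist}). Hence the theorem of \cite{KS}, which allows outflow, is false for $\alpha=2$, and the condition $Q=0$, adopted in \cite{JS} for simplicity, cannot be dropped. The function $k$ is given by \eqref{gamma}, and $k(0+)=1/(80\pi^2)$.
\end{Remark}

The proof also gives a rigidity statement.

\begin{Theorem}\label{rigid}
Let $u$ be an $N$-symmetric solution of \eqref{nse} in $\rt\setminus\{0\}$ with $N\ge N_0(M)$. If $|x||u|\le M$ and $x\cdot\nabla(x\cdot u)\le\ve(M)$ everywhere, then $u$ is a Landau solution. In particular, for every $\beta\in\mathbb R$, each axi-symmetric solution in $\rt\setminus\{0\}$ with sufficiently small $\sup|x||u-U^{\beta e_3}|$ is a Landau solution.
\end{Theorem}

For small solutions, a $(-1)$-homogeneous leading term was first obtained in \cite{NP}, and rigidity in $\rt\setminus\{0\}$ is proved in \cite{MT}. Much less is known near large Landau solutions. Kwon and Tsai \cite{KT} asked whether axi-symmetric discretely self-similar solutions can bifurcate from them. They treated the swirl component rigorously, and gave numerical evidence against bifurcation for the remaining fourth order equation when the parameter $A$ in \eqref{landau} is at least $1.01$. Theorem~\ref{rigid} excludes such bifurcations for all $A>1$ and all periods. Shi and Zhang \cite{SZ} determined the $(-1)$-homogeneous kernel of the linearization at every $U^b$. They deduced rigidity, without symmetry, for discretely self-similar solutions whose scaling factor is close to~$1$.

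A logarithmic term caused by outflow appears in the formal theory of axi-symmetric jets, where it goes back to Gol'dshtik and Yavorskii \cite{GY}. See \cite{GZ,Ya} for recent accounts of that theory. Our contribution on this point is to prove the expansion and to show that the coefficient never vanishes.

The proof rests on a spectral gap: for \emph{every} $b$, the equation linearized at $U^b$ has no axi-symmetric homogeneous solution with decay strictly between $|x|^{-1}$ and $|x|^{-2}$. We write the fourth order equation for the stream function as a pair of Schr\"odinger equations, in two different ways. Each pair has a positive energy identity on one edge of the gap. These identities prevent eigenvalues from entering the gap as $|b|$ grows.

We do not solve the general large data problem. Whether \eqref{slow} follows from \eqref{bound} remains open, and we have no corresponding identities for the low non-zero angular modes. For small $b$ those modes were computed in \cite{JS}, and we use that computation in case (a). Case (b) and Theorem~\ref{rigid} do not depend on it.

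Section~\ref{prelim} collects standard estimates and linear theory. Section~\ref{linear} proves the gap and computes the logarithmic term. Section~\ref{pert} contains the non-linear argument.

\section{Preliminaries}\label{prelim}

Put $r=|x|$ and $t=\log r$. We write $v=O_*(r^{-\alpha})$ if $\nabla^jv=O(r^{-\alpha-j})$ for all $j\ge0$. The scaling $u(x)\to su(sx)$ preserves \eqref{nse}, \eqref{bound}, the force, and upper bounds for $x\cdot\nabla(x\cdot u)$.

We use two consequences of the interior estimates for the Stokes system; see \cite{ST} and \cite[Section 2]{KS}. If \eqref{nse} and \eqref{bound} hold for $r>R$, then, after adding a constant to $p$,
\begin{equation}\label{est1}
r^{j+1}|\nabla^ju|+r^{j+2}|\nabla^jp|\le c(j,M)\qquad(r\ge2R).
\end{equation}
We always normalize $p$ in this way. It follows that $|b|\le B(M)$, where one can take $B(M)=cM$ for $M\le1$. Next, $v=u-U^b$ and $q=p-P^b$ solve the linear system $-\Delta v+u\nabla v+v\nabla U^b+\nabla q=0$, $\div v=0$. Therefore, if $|v|\le\delta r^{-\alpha}$ for $r>R$ with $1\le\alpha\le2$, then
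\begin{equation}\label{est2}
r^{j+\alpha}|\nabla^jv|+r^{j+\alpha+1}|\nabla^jq|\le c(j,M)\,\delta\qquad(r\ge4R).
\end{equation}
The same holds with $U^b$ replaced by any Landau solution obeying \eqref{bound}.

Let $b=\beta e_3$ and $U=U^b$. The linearized operator is
$$
L_\beta(v,q)=(-\Delta v+U\nabla v+v\nabla U+\nabla q,\ \div v).
$$
For $\lambda\in\mathbb C$, let $\NN_\beta(\lambda)$ be the space of complex solutions of $L_\beta(v,q)=0$ in $\rt\setminus\{0\}$ which are finite sums
$$
v=r^{\lambda-1}\sum_j t^jv_j(x/r),\qquad q=r^{\lambda-2}\sum_jt^jq_j(x/r).
$$
If this space is non-trivial, we call $\lambda$ an \emph{exponent} and the dimension its \emph{multiplicity}. For $\lambda\ne2$ the field $v$ determines $q$, which we often omit. The space splits into the subspaces $\NN^m_\beta(\lambda)$, $m\in\mathbb Z$, of fields whose spherical components depend on the azimuth $\varphi$ through $e^{im\varphi}$.

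In the unknowns $rv,r^2q$, the operator $L_\beta$ is a Douglis--Nirenberg elliptic system on $\mathbb R\times S^2$ with coefficients independent of $t$, and $\beta$ enters only the lower order terms. The exponents are the eigenvalues of the associated operator pencil, with their algebraic multiplicities. The classical theory of such systems (\cite{Kon}, \cite[Chapter 3]{NPl}, \cite[Chapter 1]{KMR}, and \cite{GS} for the stability of multiplicities) gives the following.

\begin{Lemma}\label{kon}
\begin{itemize}
\item[(i)] A vertical strip of finite width contains finitely many exponents, each of finite multiplicity. They stay bounded when $\beta$ stays bounded.
\item[(ii)] Under a small change of $\beta$, a compact set free of exponents remains so, and the total multiplicity in a disc with no exponent on its boundary is unchanged.
\item[(iii)] If no exponent has real part $1-\alpha$, then $L_\beta$ is an isomorphism from $\{r^\alpha v\in H^2,\ r^{\alpha+1}q\in H^1\}$ onto $\{r^{\alpha+2}h\in L^2,\ r^{\alpha+1}h_0\in H^1\}$. The Sobolev spaces are those of $\mathbb R\times S^2$.
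\item[(iv)] Let $\alpha_1<\alpha<\alpha_2$. Suppose that, near infinity, $L_\beta(v,q)=(h,0)$ with $(v,rq)=O_*(r^{-\alpha_1})$ and $h=O_*(r^{-\alpha_2-2})$. Then $(v,q)$ is a sum of elements of the spaces $\NN_\beta(\lambda)$ with $1-\alpha\le\Re\lambda\le1-\alpha_1$ and of a remainder with $(\tilde v,r\tilde q)=O_*(r^{-\alpha})$.
\item[(v)] If $L_\beta(v,q)=0$ and $(v,rq)=O_*(r^{-1})$ in all of $\rt\setminus\{0\}$, then $(v,q)$ is a sum of elements of the spaces $\NN_\beta(\lambda)$ with $\Re\lambda=0$.
\end{itemize}
Since $L_\beta$ commutes with rotations about the $x_3$-axis, these statements also hold within each mode $m$ and within the $N$-symmetric fields.
\end{Lemma}

For $\beta=0$ the exponents can be read off from the multipole expansion of decaying Stokes flows. Let $G$ be the Stokes fundamental tensor. In $-2<\Re\lambda<1$ the only exponents are $0$ and $-1$. The space $\NN_0(0)$ is spanned by the three fields $Ge_j$. The space $\NN_0(-1)$ has dimension $9$ and is spanned by the $\partial_iGe_j$ and $x/r^3$. Its modes $m=0,\pm1,\pm2$ have dimensions $3,2,1$ respectively. In particular,
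\begin{equation}\label{stokes}
\dim\NN^0_0(0)=1,\qquad\dim\NN^0_0(-1)=3.
\end{equation}

\begin{Lemma}\label{high}
For each $B$ there is $N_1(B)\ge2$ such that $\NN^m_\beta(\lambda)=0$ whenever $|\beta|\le B$, $-2\le\Re\lambda\le1$ and $|m|\ge N_1(B)$.
\end{Lemma}

\begin{proof}
A non-trivial $\NN^m_\beta(\lambda)$ contains an element without logarithms, namely the coefficient of the highest power of $t$. Normalize it by $\max_{S^2}|v|=1$. By Lemma~\ref{kon}(i), $|\lambda|\le c(B)$, and interior estimates give $|\nabla v|\le c(B)$ on $S^2$. Differentiating in $\varphi$, we get $|m|\le c(B)$.
\end{proof}

\section{The Linearization at the Landau Solutions}\label{linear}

We use polar coordinates $r,\theta,\varphi$. For $A>1$ put
$$
\mu=\cos\theta,\quad S=1-\mu^2,\quad W=A-\mu,\quad\kappa=A^2-1,\quad
E=\frac{\kappa}{W^2},\quad F=\frac S{W^2}.
$$
We will repeatedly use
\begin{equation}\label{alg}
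E+F+1=2A/W,\qquad E+F-1=2\mu/W.
\end{equation}
In this section a prime denotes $\partial_\mu$, and $\int$ means $\int_{-1}^1d\mu$.

An axi-symmetric div-free field is described by a stream function $\Psi$ and a swirl $\Gamma$:
$$
u_r=-\frac{\Psi'}{r^2},\qquad u_\theta=-\frac{\partial_r\Psi}{r\sin\theta},\qquad
u_\varphi=\frac\Gamma{r\sin\theta}.
$$
Let $\Omega=(\operatorname{curl}u)_\varphi/(r\sin\theta)=-\partial_r^2\Psi/(r^2S)-\Psi''/r^4$, and let
$$
D=-S\partial_\mu^2+4\mu\partial_\mu=-S^{-1}\partial_\mu S^2\partial_\mu .
$$
Then \eqref{nse} takes the familiar form
\begin{equation}\label{axi}
\begin{aligned}
\Big(-\partial_r^2-\frac4r\partial_r+\frac D{r^2}+u\cdot\nabla\Big)\Omega&=\frac{\partial_3(\Gamma^2)}{r^4S^2},\\
\Big(-\partial_r^2-\frac S{r^2}\partial_\mu^2+u\cdot\nabla\Big)\Gamma&=0,
\end{aligned}
\end{equation}
where $u\cdot\nabla=r^{-2}(\partial_r\Psi\,\partial_\mu-\Psi'\partial_r)$.

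The operator $D$ is minus the Laplacian of the $4$-sphere on zonal functions. For real $c\in C^\infty[-1,1]$, the operator $D+c$ is thus symmetric with respect to $S\,d\mu$ and obeys the Fredholm alternative in $C^\infty[-1,1]$. Its kernel is at most one-dimensional, because $S^2$ times the Wronskian of two solutions is constant. By \eqref{alg},
\begin{equation}\label{conj}
D(W^jh)=W^j\Big[Dh+\frac{2jS}Wh'-j(j+1)Fh-2j(E-1)h\Big].
\end{equation}

The Landau solution $U=U^{\beta e_3}$, $\beta>0$, has $\Gamma=0$ and
\begin{equation}\label{landau}
\Psi=\frac{2rS}W,\qquad \Psi'=2r(1-E),\qquad\Omega=\frac{4\kappa}{r^3W^3}.
\end{equation}
Its force is (see \cite[Section 3]{KS})
$$
\frac\beta{16\pi}=A+\frac{A^2}2\log\frac{A-1}{A+1}+\frac{4A}{3\kappa}
=\sum_{j\ge0}\Big(\frac43-\frac1{2j+3}\Big)A^{-2j-1}.
$$
The series defines a diffeomorphism from $1/A\in(-1,1)$ onto $\beta\in\mathbb R$. Hence $U^{\beta e_3}$ and $P^{\beta e_3}$ depend smoothly on $\beta\in\mathbb R$.

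Fix $\beta>0$. Consider an axi-symmetric solution of $L_\beta(v,q)=0$ with zero outflow. Its stream function $-r^2\int_{-1}^\mu v_r\,d\mu$ vanishes at $\mu=\pm1$. So we can write the quantities $\Psi,\Omega,\Gamma$ belonging to $v$ as
$$
rS\phi,\qquad r^{-3}\omega,\qquad Sy/W,
$$
where $\phi,\omega,y$ are smooth functions of $(t,\mu)\in\mathbb R\times[-1,1]$ and $\omega=(D+2-\dt-\dt^2)\phi$. With $D_1=D+(2S/W)\partial_\mu$, the linearization of \eqref{axi} reads
\begin{gather}
D_1\omega+(\dt-3)(2E-2-\dt)\omega
+12E\Big[\frac{S\phi'-2\mu\phi}W+F(1+\dt)\phi\Big]=0,\label{vort}\\
(D+2)y+(2E-1-\dt)\dt y=0.\label{swirl}
\end{gather}
The main step is to introduce the unknowns
$$
f=W(\omega-6E\phi),\qquad g=f+4A(1+\dt)\phi .
$$

\begin{Lemma}\label{system}
Let $H=D+2F-4E+4$. Then $H(W^{-2})=0$, and
\begin{align}
(D+2-6E-\dt-\dt^2)\phi&=f/W,\label{ephi}\\
Hf+(2E+1-\dt)\dt f&=-6Eg,\label{ef}\\
(D+2-\dt-\dt^2)g&=2F\dt f.\label{eg}
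\end{align}
\end{Lemma}

\begin{proof}
The first claim follows from \eqref{conj}, and \eqref{ephi} is the definition of $f$. Formula \eqref{conj} also gives
\begin{align*}
D_1(f/W)&=W^{-1}(D+2E+2F-2)f,\\
D_1(E\phi)&=E\big[D\phi-(2S/W)\phi'+(4E+2F-4)\phi\big].
\end{align*}
Insert $\omega=f/W+6E\phi$ in \eqref{vort}. The part $f/W$ contributes $W^{-1}$ times the left side of \eqref{ef}. In the other terms $\phi'$ cancels. After eliminating $D\phi$ by \eqref{ephi} and using \eqref{alg}, they add up to
$$
6E\big[f/W+2(E+F+1)(1+\dt)\phi\big]=6Eg/W .
$$
Thus \eqref{ef} is \eqref{vort} multiplied by $W$. Finally, by \eqref{ef} and \eqref{ephi},
\begin{align*}
(D+2-\dt-\dt^2)f&=(4E-2F-2)f-2(E+1)\dt f-6Eg,\\
(D+2-\dt-\dt^2)(g-f)&=2(E+F+1)(1+\dt)f+6E(g-f).
\end{align*}
The sum of these two equations is \eqref{eg}.
\end{proof}

The outflow of an element of $\NN^0_\beta(\lambda)$ is constant, and it is $r^{1+\lambda}$ times a polynomial in $t$. So it vanishes unless $\lambda=-1$. When it vanishes, $\phi,f,g,y$ are $e^{\lambda t}$ times polynomials in $t$. The operator $\dt-\lambda$ maps solutions to solutions and lowers the degree by one. To exclude logarithms it is therefore enough to exclude degree one.

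\begin{Lemma}\label{edge0}
For $\beta>0$, the only exponent of the mode $m=0$ on the line $\Re\lambda=0$ is $\lambda=0$, and $\NN^0_\beta(0)$ is spanned by $\partial_\beta U$.
\end{Lemma}

\begin{proof}
Take a solution of degree zero, so that $\dt$ becomes $i\xi$ with $\xi\in\mathbb R$. Multiplying \eqref{swirl} by $S\bar y$ and taking the real part of the integral gives $y=0$. (This part is known from \cite{KT}.) Integration by parts, \emph{without} the weight $S$, shows that
$$
a_0(g):=\Re\int\bar g\,(D+2)g=\int\big(S|g'|^2+|g|^2\big)+|g(1)|^2+|g(-1)|^2 .
$$
Multiply \eqref{eg} by $\bar g$ and take the real part. Multiply \eqref{ef} by $S\bar f$ and take the imaginary part. Since $SE=\kappa F$, we obtain
$$
a_0(g)+\xi^2\int|g|^2=2\xi\Im\int Fg\bar f,\qquad
\xi\int(2E+1)S|f|^2=-6\kappa\Im\int Fg\bar f .
$$
Consequently
\begin{equation}\label{id0}
a_0(g)+\xi^2\int|g|^2+\frac{\xi^2}{3\kappa}\int(2E+1)S|f|^2=0 .
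\end{equation}
If $\xi\ne0$, then $f=g=0$, and hence $\phi=0$. If $\xi=0$, then $g=0$ and $Hf=0$. So $\phi=-f/(4A)$ is a multiple of $W^{-2}$, which by \eqref{landau} corresponds to $\partial_\beta U$.

Suppose there is a solution of degree one at $\lambda=0$. We may take it real, with $f=tf_0+f_1$, $f_0=W^{-2}$, and with $g$ independent of $t$. Then $(D+2)g=2Ff_0$ and $Hf_1+(2E+1)f_0=-6Eg$. Testing the latter equation with $Sf_0$ gives
$$
0<\int(2E+1)Sf_0^2=-6\kappa\int Ff_0g=-3\kappa\,a_0(g)\le0,
$$
a contradiction.
\end{proof}

\begin{Lemma}\label{edge1}
For $\beta>0$, the only exponent of the mode $m=0$ on the line $\Re\lambda=-1$ is $\lambda=-1$. The space $\NN^0_\beta(-1)$ has the basis
$$
\partial_3U,\qquad Z=\frac{e_3\times x}{r^3W^2},\qquad Y=\gamma\log r\;\partial_3U+Y_0 .
$$
Here $Y_0$ is $(-2)$-homogeneous and $\gamma>0$. The outflow of $Y$ is $4\pi$, and that of the other two fields is zero.
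\end{Lemma}

The swirling field $Z$ is not new; see for example \cite{JS}.

\begin{proof}
Put $\nu=\dt+1$, $J=D+2-6E$ and $K=D+2F+2$. Equations \eqref{ephi}, \eqref{ef} and \eqref{swirl} become
\begin{align}
J\phi+(\nu-\nu^2)\phi&=f/W,\label{nphi}\\
Kf+(2E+3-\nu)\nu f&=-24AE\,\nu\phi,\label{nf}\\
(D+2-2E)y+(2E+1-\nu)\nu y&=0.\label{ny}
\end{align}

\emph{Step 1: the swirl.} For a solution of degree zero, $\nu$ becomes $i\xi$. The imaginary part of \eqref{ny} tested with $S\bar y$ is $\xi\int(2E+1)S|y|^2=0$. For $\xi=0$ the solutions are the multiples of $1/W$, by \eqref{conj}, and this gives $Z$. A solution of degree one would require $\int(2E+1)SW^{-2}=0$, which is false.

\emph{Step 2: no swirl and no outflow.} Set $a_1(f)=\Re\int SW\bar fKf$ and $h=Wf$. By \eqref{conj}, $WKf=Dh-(2S/W)h'+2(E+F)h$. Therefore
\begin{align*}
a_1(f)&=\int\Big(\frac{S^2}W|h'|^2-\frac{S^2}{W^2}\Re(h'\bar h)+\frac{2S}W(E+F)|h|^2\Big)\\
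&=\int\frac SW\Big(S|h'|^2+(E+2F+1)|h|^2\Big),
\end{align*}
where we used $\frac12(S^2/W^2)'=(S/W)(1-E)$. So $a_1$ is positive definite.

Let $\nu=i\xi$. Test \eqref{nf} with $SW\bar f$ and take the real part. Test \eqref{nphi} with $S\bar\phi$ and take the imaginary part. With $I=\Im\int S\phi\bar f/W$, this gives
$$
a_1(f)+\xi^2\int SW|f|^2=24A\kappa\,\xi I,\qquad \xi\int S|\phi|^2=-I .
$$
Consequently
\begin{equation}\label{id1}
a_1(f)+\xi^2\int SW|f|^2+24A\kappa\,\xi^2\int S|\phi|^2=0 .
\end{equation}
If $\xi\ne0$, then $\phi=0$. If $\xi=0$, then $f=0$ and $J\phi=0$. The kernel of $J$ is spanned by
$$
\phi_*=2(1-A\mu)/W^2,
$$
and $S\phi_*$ is the stream function of $\partial_3U$.

A real solution of degree one could be written as $\phi=e^{-t}(t\phi_*+\phi_1)$, $f=e^{-t}f_1$, with $J\phi_1+\phi_*=f_1/W$ and $Kf_1=-24AE\phi_*$. This is impossible, since it implies
$$
0<\int S\phi_*^2=\int\frac{S\phi_*f_1}W=-\frac{a_1(f_1)}{24A\kappa}\le0 .
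$$

\emph{Step 3: outflow.} The outflow is a linear functional on $\NN^0_\beta(-1)$, and we have shown that its kernel is spanned by $\partial_3U$ and $Z$. It remains to construct $Y$. We seek it as the sum of $x/r^3$ and a swirl-free field with
$$
\phi=e^{-t}(\gamma t\phi_*+\phi_1(\mu)),\qquad f=e^{-t}f_1(\mu).
$$
The field $x/r^3$ is curl-free. It enters \eqref{vort} only by transporting the function $\Omega$ of \eqref{landau}, which adds $-12Ee^{-t}/W$ to the left side. This adds $12Ee^{-t}$ to the right side of \eqref{nf}. We must therefore solve
\begin{equation}\label{source}
Kf_1=12E-24A\gamma E\phi_*,\qquad J\phi_1=f_1/W-\gamma\phi_* .
\end{equation}
The operator $K$ is positive, hence invertible. Let $z=K^{-1}(E\phi_*)$. From \eqref{alg} and \eqref{conj} we find
$$
K\Big(1+\frac{2A}W\Big)=\frac{6A^2+2}{W^2},\qquad
J(W+2A)=6W-\frac{6\kappa}W\Big(1+\frac{2A}W\Big).
$$
The first identity gives
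$$
f_1=\frac{6\kappa}{3A^2+1}\Big(1+\frac{2A}W\Big)-24A\gamma z .
$$
The second identity, tested with $S\phi_*$, gives
$$
\kappa\int\frac{S\phi_*}W\Big(1+\frac{2A}W\Big)=\int SW\phi_*
=2\int S\,\frac{1-A\mu}{A-\mu}=2A\int\frac{S^2}{A^2-\mu^2}.
$$
In the last step we took the even part of the integrand. Also $\int S\phi_*z/W=a_1(z)/\kappa$. The second equation in \eqref{source} is solvable exactly when its right side is orthogonal to $\phi_*$ with respect to $S\,d\mu$, that is, when
\begin{equation}\label{gamma}
\gamma\Big(\int S\phi_*^2+\frac{24A}\kappa a_1(z)\Big)
=\frac{12A}{3A^2+1}\int\frac{S^2}{A^2-\mu^2}.
\end{equation}
This determines $\gamma$ and shows that $\gamma>0$.

The resulting field $Y$ satisfies the curl of the linearized equation in the simply connected set $\rt\setminus\{0\}$. Integrating from infinity, we obtain its pressure, which is $\gamma\log r\,\partial_3P^b$ plus a $(-3)$-homogeneous function.
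\end{proof}

We define $k(\beta)=\gamma/(4\pi\beta)$ for $\beta>0$. As $A\to\infty$ we have $A\phi_*\to-2\mu$, $Az\to-\mu/3$ and $A\beta\to16\pi$. Then \eqref{gamma} gives $A\gamma\to4/5$, so that $k(\beta)\to1/(80\pi^2)$. We take this limit as $k(0)$.

\begin{Lemma}\label{gap}
For every $\beta\ge0$, the mode $m=0$ has no exponent with $-1<\Re\lambda<0$.
\end{Lemma}

\begin{proof}
All exponents in this proof belong to the mode $m=0$. Let $n(\beta)$ be their total multiplicity in the open strip. By Lemmas~\ref{edge0}, \ref{edge1} and \eqref{stokes}, for every $\beta\ge0$ the only exponents on the boundary of the strip are $0$ and $-1$, with multiplicities $1$ and $3$.

Fix $\beta_0\ge0$. Surround its exponents in the closed strip by small disjoint discs containing no further exponents, such that the discs around the interior ones lie in the open strip. By Lemma~\ref{kon}(i),(ii), for $\beta\ge0$ near $\beta_0$ all exponents in the closed strip lie in these discs, and each disc keeps its total multiplicity. In the discs around $0$ and $-1$, this multiplicity is used up by the centers. Hence $n$ is locally constant on $[0,\infty)$. Since $n(0)=0$, it vanishes identically.
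\end{proof}

\section{Perturbation Analysis}\label{pert}

If $u$ is $N$-symmetric with $N\ge2$, then $b=\beta e_3$. After a reflection we may assume $\beta\ge0$, and we do so throughout. We measure the distance from the Landau solution with the same force by
$$
d(R)=\sup_{|x|>R}|x|\,|u(x)-U^b(x)|.
$$

\begin{Lemma}\label{close}
Given $M,\delta>0$, there are $\ve\in(0,1)$ and $N_2\ge2$ with the following property. If $u$ is an $N$-symmetric solution in $\{r>R\}$ with $N\ge N_2$, $r|u|\le M$ and $x\cdot\nabla(x\cdot u)\le\ve$, then $d(R/\ve)\le\delta$.
\end{Lemma}

\begin{proof}
Otherwise there are counterexamples $u_j$ with $\ve_j\to0$ and $N_j\to\infty$. After scaling, $R_j\le\ve_j$ and $|u_j-U^{b_j}|>\delta$ at some point of the unit sphere. By \eqref{est1}, a subsequence converges locally smoothly, together with the pressures, to a solution $u$ in $\rt\setminus\{0\}$. It is axi-symmetric and has force $b=\lim b_j$. It satisfies $r|u|\le M$, $\partial_r(x\cdot u)\le0$ and $u\ne U^b$.

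The outflow of $u$ is constant and is $O(r)$ as $r\to0$, so it is zero. Thus $x\cdot u$ has mean zero on each sphere, and so does $\partial_r(x\cdot u)$. The latter function has a sign, so it vanishes. It follows that $\Psi=r\psi(\mu)$.

For the swirl we use the maximum principle with a rescaling, in the spirit of \cite{KNSS}. We have $|\Gamma|\le M\sin\theta$. If $\Gamma\not\equiv0$, rescale along a maximizing sequence for $|\Gamma|$ and pass to a limit. We obtain a solution of the second equation in \eqref{axi} with a non-zero extremum off the axis. By the strong maximum principle it is constant, which contradicts $|\Gamma|\le M\sin\theta$.

Hence $u$ is $(-1)$-homogeneous. By \cite{Sverak} it is the Landau solution with force $b$, a contradiction.
\end{proof}

In the next lemma, conservation of the force removes the neutral mode $\partial_\beta U$. A similar normalization is used for discretely self-similar solutions in \cite{SZ}.

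\begin{Lemma}\label{half}
Given $B$, there are $\delta>0$ and $\Lambda>1$ with the following property. If $u$ is an $N$-symmetric solution in $\{r>R\}$ with $N\ge N_1(B)$, $|b|\le B$ and $d(R)\le\delta$, then $d(\Lambda R)\le\frac12d(R)$.
\end{Lemma}

\begin{proof}
Otherwise there are counterexamples $u_j$ with $0<d_j=d(R_j)\to0$ and $\Lambda_j\to\infty$. After scaling, $R_j\to0$ and $|u_j-U^{b_j}|>d_j/2$ at some point of the unit sphere. By \eqref{est2}, along a subsequence $b_j\to\beta e_3$ and
$$
d_j^{-1}(u_j-U^{b_j},\,p_j-P^{b_j})\to(v,q)
$$
locally smoothly in $\rt\setminus\{0\}$. The limit satisfies $L_\beta(v,q)=0$, $(v,rq)=O_*(r^{-1})$ and $v\ne0$. We may assume that the orders of symmetry are constant or tend to infinity. In both cases $v$ is $N$-symmetric for some $N\ge N_1(B)$.

By Lemmas~\ref{kon}(v), \ref{high} and \ref{edge0} (or \eqref{stokes} if $\beta=0$), we have $(v,q)=c\,\partial_\beta(U^{\beta e_3},P^{\beta e_3})$ for some constant $c$. Since $u_j$ and $U^{b_j}$ have the same force, \eqref{force} gives in the limit
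$$
\int_{r=1}(q\delta_{3i}+U_3v_i+v_3U_i-\partial_iv_3-\partial_3v_i)n_i=0 .
$$
Differentiating \eqref{force} along the Landau family shows that this integral equals $c$. Thus $v=0$, a contradiction.
\end{proof}

Given $M$, we now take $\delta,\Lambda$ from Lemma~\ref{half} with $B=B(M)$. We then take $\ve(M)=\ve$ and $N_2$ from Lemma~\ref{close}, and set $N_0(M)=\max(N_1(B),N_2)$.

\begin{proof}[Proof of Theorem~\ref{main}]
Choose coordinates so that $b=\beta e_3$ with $\beta\ge0$. The differences $v=u-U^b$ and $q=p-P^b$ satisfy
$$
L_\beta(v,q)=(-v\nabla v,0).
$$
Fix $\eta\in(0,\frac14)$ so that no exponent has $-1-\eta\le\Re\lambda<-1$.

\emph{Case (b).} By \eqref{slow} and Lemma~\ref{close}, $d(R)\le\delta$ for some $R$. Iterating Lemma~\ref{half} and using \eqref{est2}, we get $(v,rq)=O_*(r^{-1-\sigma})$ for some $\sigma\in(0,1)$. Then $v\nabla v=O_*(r^{-3-2\sigma})$. By Lemmas~\ref{high} and \ref{gap}, the $N$-symmetric fields have no exponent in $-1<\Re\lambda<0$. So Lemma~\ref{kon}(iv) allows us to replace $\sigma$ by any number below $\min(2\sigma,1)$. After finitely many steps we reach
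\begin{equation}\label{74}
(v,rq)=O_*(r^{-7/4}).
\end{equation}
Apply Lemma~\ref{kon}(iv) once more, with $\alpha_1=\frac74$, $\alpha=2+\eta$ and $\alpha_2=\frac52$. Up to the errors in \eqref{expu} and \eqref{expp}, $(v,q)$ is an element of $\NN^0_\beta(-1)$. If $\beta=0$, this element is homogeneous and we are done. If $\beta>0$, Lemma~\ref{edge1} gives
$$
v=c_0Y+c_1\partial_3U+c_2Z+O_*(r^{-2-\eta}),
$$
and similarly for $q$. Comparing the outflows as $r\to\infty$ shows that $c_0=Q/(4\pi)$. Since $\gamma\,\partial_3U/(4\pi)=k(\beta)(b\cdot\nabla)U^b$, this proves \eqref{expu} and \eqref{expp}.

\emph{Case (a).} For small $\ve_0$, estimate \eqref{74} follows from \cite[Theorem 1]{KS} and \eqref{est2}. The case $\beta=0$ is then handled as above, with $\NN_0(-1)$ in place of $\NN_0^0(-1)$. Let $0<\beta\le c\ve_0$. By Lemma~\ref{kon}(i),(ii), the exponents in $-\frac32\le\Re\lambda\le-\frac12$ have total multiplicity $9$.

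We now use the eigenvalue computation of Jia and \v Sver\'ak (\cite{JS}, Theorem 1.1 and its proof; their eigenvalues are our $-\lambda$). It states that, for small $\beta>0$, each of the four modes $m=\pm1,\pm2$ has an exponent
\begin{equation}\label{js}
\lambda=-1-\frac{m^2}{15A^2}+O(A^{-3}).
\end{equation}
These four lie to the left of the line $\Re\lambda=-1$. The remaining multiplicity $5$ is accounted for by the independent elements $\partial_1U,\partial_2U,\partial_3U,Z,Y$ of $\NN_\beta(-1)$. By Lemma~\ref{kon}(iv), $v$ is a combination of these five fields up to $O_*(r^{-2-\eta})$. Only $Y$ has an outflow or a logarithm, and we conclude as in case (b).

The last assertion of the theorem holds because $k>0$ and $(b\cdot\nabla)U^b\not\equiv0$ for $b\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Lemmas~\ref{close} and \ref{half} apply for every $R>0$. Letting $R\to0$, we get first $d(0)\le\delta$ and then $d(0)\le\frac12d(0)$. Hence $u=U^b$. For the second statement take $M=1+\sup r|U^{\beta e_3}|$. Since $x\cdot\nabla(x\cdot U^{\beta e_3})=0$, estimate \eqref{est2} gives $x\cdot\nabla(x\cdot u)\le\ve(M)$ when $\sup r|u-U^{\beta e_3}|$ is small.
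\end{proof}

It remains to show that the logarithm actually occurs.

\begin{Lemma}\label{exist}
For every $\beta>0$ and $Q\in\mathbb R$ there is an axi-symmetric solution of \eqref{nse} outside some ball, with force $b=\beta e_3$ and outflow $Q$, such that $u-U^b=O_*(r^{-3/2})$. It satisfies (b). If $\beta$ is small, it also satisfies (a) outside a larger ball.
\end{Lemma}

\begin{proof}
Let $w=QY/(4\pi)$ and $\chi_R(x)=\chi(r/R)$, where $\chi$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. By Lemma~\ref{gap}, Lemma~\ref{kon}(iii) applies to axi-symmetric fields with $\alpha=\frac32$. Write $\|v\|=\|r^{3/2}v\|_{H^2(\mathbb R\times S^2)}$. Then $\|\chi_1w\|<\infty$, and the embedding $H^2\subset L^\infty$ gives
$$
\|r^{7/2}\chi_R\,v_1\nabla v_2\|_{L^2(\mathbb R\times S^2)}\le cR^{-1/2}\|v_1\|\,\|v_2\| .
$$
For large $R$, the contraction principle therefore yields a solution of
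$$
L_\beta(v,q)=\big(-\chi_R\,(w+v)\nabla(w+v),\,0\big),\qquad\|v\|\le1 .
$$
The field $u=U^b+w+v$ solves \eqref{nse} for $r>2R$, and is smooth there. The outflow of $v$ is constant and is $O(r^{1/2})$ as $r\to0$, so the outflow of $u$ is $Q$. By \eqref{est2}, $u-U^b=O_*(r^{-3/2})$, with the corresponding bound for the pressure. Letting the radius in \eqref{force} tend to infinity shows that the force is $b$. The last two assertions follow from the same decay.
\end{proof}

\begin{Remark}
It is left open in \cite{JS} whether the exponents \eqref{js} are real. They are. Complex conjugation combined with the reflection $x_2\to-x_2$ maps $\NN^m_\beta(\lambda)$ onto $\NN^m_\beta(\bar\lambda)$. By the count in the proof of case (a), each of the modes $m=\pm1,\pm2$ has just one exponent near $-1$ which differs from $-1$. It must therefore equal its conjugate.
\end{Remark}

\begin{thebibliography}{99}
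\small
\bibitem{GZ} A. M. Gaifullin, V. V. Zhvick, Laminar submerged jets of incompressible fluid at large Reynolds numbers, Phys. Usp. 66 (2023), 1142--1153.
\bibitem{GS} I. C. Gohberg, E. I. Sigal, An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e, Math. USSR-Sb. 13 (1971).
\bibitem{GY} M. A. Gol'dshtik, N. I. Yavorskii, On submerged jets, J. Appl. Math. Mech. 50 (1986).
\bibitem{JS} H. Jia, V. \v Sver\'ak, Refined asymptotics of the steady Navier Stokes equation around small Landau solutions, arXiv:2605.24200.
\bibitem{KNSS} G. Koch, N. Nadirashvili, G. Seregin, V. \v Sver\'ak, Liouville theorems for the Navier-Stokes equations and applications, Acta Math. 203 (2009).
\bibitem{Kon} V. A. Kondrat'ev, Boundary value problems for elliptic equations in domains with conical or angular points, Trudy Moskov. Mat. Obshch. 16 (1967).
\bibitem{KS} A. Korolev, V. \v Sver\'ak, On the large-distance asymptotics of steady state solutions of the Navier-Stokes equations in 3D exterior domains, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 303--313; arXiv:0711.0560.
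\bibitem{KMR} V. A. Kozlov, V. G. Maz'ya, J. Rossmann, Spectral Problems Associated with Corner Singularities of Solutions to Elliptic Equations, AMS, 2001.
\bibitem{KT} H. Kwon, T.-P. Tsai, On bifurcation of self-similar solutions of the stationary Navier-Stokes equations, Commun. Math. Sci. 19 (2021); arXiv:2011.02800.
\bibitem{Landau} L. D. Landau, A new exact solution of the Navier-Stokes equations, Dokl. Akad. Nauk SSSR 43 (1944).
\bibitem{MT} H. Miura, T.-P. Tsai, Point singularities of 3D stationary Navier-Stokes flows, J. Math. Fluid Mech. 14 (2012).
\bibitem{NP} S. A. Nazarov, K. Pileckas, On steady Stokes and Navier-Stokes problems with zero velocity at infinity in a three-dimensional exterior domain, J. Math. Kyoto Univ. 40 (2000).
\bibitem{NPl} S. A. Nazarov, B. A. Plamenevsky, Elliptic Problems in Domains with Piecewise Smooth Boundaries, de Gruyter, 1994.
\bibitem{SZ} Y. Shi, L. Zhang, Rigidity of Landau solution in the rotated self-similar class, arXiv:2609.24261.
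\bibitem{Sverak} V. \v Sver\'ak, On Landau's solutions of the Navier-Stokes equations, J. Math. Sci. 179 (2011); arXiv:math/0604550.
\bibitem{ST} V. \v Sver\'ak, T.-P. Tsai, On the spatial decay of 3-D steady-state Navier-Stokes flows, Comm. Partial Differential Equations 25 (2000).
\bibitem{Ya} N. I. Yavorskii, On the role of the hidden integral of motion in the theory of non-self-similar submerged jets of a viscous incompressible fluid, Prikl. Mekh. Tekh. Fiz. 65 (2024), no. 5, 223--242.
\end{thebibliography}

\end{document}
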